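# Global existence of shock fronts for the nonisentropic compressible Euler equations in a gas expanding into vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and nonlinear stability of a shock front for the full compressible Euler equations in three dimensions. No symmetry, irrotationality or isentropy is assumed. The gas is polytropic with $\frac97<\gamma<\frac53$. Ahead of the shock it follows a linearly expanding flow, for example a nonisentropic affine motion with a physical vacuum boundary. A weak shock launched from an arbitrary closed surface persists for all time, and its strength is asymptotic to a positive multiple of $t^{-(5-3\gamma)/4}$. The front becomes characteristic as $t\to\infty$. The main step is an energy estimate that survives this degeneration without loss of derivatives. It rests on a cancellation in the Rankine–Hugoniot conditions along the acoustic rays.

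## 1 Introduction

An ideal gas in three space dimensions obeys the conservation laws
$$\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \partial_tE+\operatorname{div}((E+p)\mathbf u)=0.\tag{1.1}$$
Here $\rho$ is the density, $\mathbf u$ the velocity and $E=\frac12\rho|\mathbf u|^2+\frac p{\gamma-1}$ the energy. The entropy $S$ is defined by
$$p=\rho^\gamma e^S,\qquad \gamma>1.\tag{1.2}$$
We have in mind a gas that fills a bounded region $\Omega(t)$ surrounded by vacuum. The boundary moves with the gas, the pressure vanishes there, and $p/\rho$ is comparable to the distance from $\partial\Omega(t)$. We allow the solution to jump across a closed surface $\Sigma(t)\subset\Omega(t)$. Across $\Sigma(t)$ the Rankine–Hugoniot conditions hold and the entropy increases.

Smooth solutions of (1.1) near a constant state can break down in finite time [21, 2, 13, 11]. Serre [19] and Grassin [8] found that expansion can prevent this. For the physical vacuum problem, local well-posedness is known from [3, 10, 12]. Sideris [22] constructed global affine motions, following an ansatz of Ovsyannikov and Dyson [4]. Their stability was proved by Hadžić–Jang [9] and Shkoller–Sideris [20] for isentropic gases, and by Rickard–Hadžić–Jang [18] for variable entropy. See also [17]. All of these global solutions are free of shocks.

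Much less is known about the long-time behavior of a multidimensional shock. Majda [14] proved local existence; see Métivier [16] for refinements and Francheteau–Métivier [5] for weak shocks. Ginsberg–Rodnianski [6] proved global stability, without symmetry, for spherical shocks in an irrotational model. Godin [7] obtained global centered waves and contact discontinuities for axisymmetric planar flows. For the full system there are two obstacles. A curved shock creates vorticity and entropy gradients, which do not disperse. A decaying shock also approaches a characteristic surface, and Majda's estimates then degenerate.

We show that expansion overcomes both obstacles. In Theorem 2.2 we construct an open set of compatible data, without symmetry, whose solutions exist globally and contain a shock for all time. We also find the exact decay law of the shock. The range of $\gamma$ includes $\frac43$ and the value $\frac75$ for air. To our knowledge this is the first such result for (1.1)–(1.2) outside the monatomic case $\gamma=\frac53$, where a special symmetry is available (Remark 2.4).

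### 1.1 Expanding Background Motions

Write $\mathbf X$ for the spatial variable, and set $b=\frac32(\gamma-1)$ and $Y=\mathbf X/t$.

**Definition 1.1.** Let $\mathcal O\subset\mathbb R^3$ be bounded and open. Consider a solution $(\bar\rho,\bar{\mathbf u},\bar S)$ that is defined for all large $t$ and is smooth for $Y\in\mathcal O$. It is *expanding on $\mathcal O$* if
$$\log(t^3\bar\rho),\qquad \bar S,\qquad t^b(\bar{\mathbf u}-Y),$$
as functions of $Y$, are bounded in $C^k(\mathcal O)$ uniformly in $t$, for every $k$.

The affine motions of [22, 18] are
$$\bar{\mathbf u}=\dot AA^{-1}\mathbf X,\qquad \bar\rho=\frac{\rho^\circ(|A^{-1}\mathbf X|)}{\det A},\qquad \bar S=S^\circ(|A^{-1}\mathbf X|),$$
where $\ddot A$ is a positive constant times $(\det A)^{1-\gamma}A^{-\top}$. They occupy $\Omega(t)=A(t)B_1$.

**Lemma 1.2.** *Let $1<\gamma<\frac53$, and let $\rho^\circ(|y|)>0$ and $S^\circ(|y|)$ be smooth in $B_1$. Then $A(t)/t$ tends to an invertible matrix $A_1$, and the affine motion is expanding on every $\mathcal O\Subset A_1B_1$.*

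*Proof.* By [22], $\dot A$ is bounded and $\det A\sim t^3$. Hence $|\ddot A|\lesssim t^{-1-2b}$, which gives the limit $A_1$. Since $b<1$, integration of $(t\dot A-A)^{\cdot}=t\ddot A$ gives $|t\dot A-A|\lesssim t^{1-b}$. So $\bar{\mathbf u}-Y=(t\dot A-A)A^{-1}Y$ is $O(t^{-b})$. The other two bounds follow from $A/t\to A_1$. ∎

## 2 Formulation and Main Global Existence Result

### 2.1 Comoving Coordinates

Define
$$\sigma=\frac{t^{-b}}b,\qquad s=-\sigma,\qquad q=\frac1\gamma\log(t^{3\gamma}p),\qquad u=t^b(\mathbf u-Y),\qquad U=(q,u,S).$$
The limit $t\to\infty$ becomes $s\to0^-$. From now on $\nabla=\nabla_Y$. Where the solution is smooth, (1.1) is equivalent to
$$\partial_sU+A(U,\nabla)U+\frac\kappa\sigma\Pi U=0,\qquad \kappa=\frac{5-3\gamma}{3(\gamma-1)}.\tag{2.1}$$
Here, for $F=(F_q,F_u,F_S)$,
$$A(U,\xi)F=(u\cdot\xi)F+(\xi\cdot F_u,\ c^2F_q\,\xi,\ 0),\qquad \Pi F=(0,F_u,0),\qquad c^2=\gamma e^{(\gamma-1)q+S/\gamma}.$$
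The matrices $A(U,\xi)$ are symmetric with respect to the form $e(F)=c^2F_q^2+|F_u|^2+F_S^2$. We call the last term of (2.1) the friction. Our assumption $\frac97<\gamma<\frac53$ means that $0<\kappa<\frac43$.

Fix a background $\bar U$ that is expanding on $\mathcal O$. Fix a smooth closed surface $\Gamma$ bounding a domain $G\Subset\mathcal O$. At time $t_0$, that is at $s_0=-\sigma_0$, the shock lies on $\Gamma$. The state is $\bar U$ outside the shock and $U=\bar U+W$ inside.

Let $\nu$ be the outward unit normal of the front and $V$ its normal speed in $(s,Y)$. Let
$$\delta=W_q|_{\rm front}=\gamma^{-1}\log(p/\bar p)$$
be the *shock strength*. The change of variables multiplies relative velocities and the sound speed by the same factor. The jump conditions therefore keep their classical form:
$$W_u=\bar c f(\delta)\nu,\qquad W_S=g(\delta),\qquad V=\bar u\cdot\nu+\bar c\,h(\delta),\tag{2.2}$$
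where
$$h^2=1+\frac{\gamma+1}{2\gamma}(e^{\gamma\delta}-1),\qquad f=\frac{e^{\gamma\delta}-1}{\gamma h},\qquad g=\gamma\delta-\gamma\log\frac h{h-f}.$$
The shock is admissible when $\delta>0$. Set $m=u\cdot\nu+c-V$. Taylor expansion gives
$$f=\delta+O(\delta^2),\quad g=O(\delta^3),\quad h'=\tfrac{\gamma+1}4+O(\delta),\quad m=\tfrac{\gamma+1}4c\,\delta+O(\delta^2).$$
In particular,
$$\bar cf'=c+O(\delta),\qquad \bar c^2fh'=cm+O(\delta^2).\tag{2.3}$$

The expected size of the shock is
$$\varepsilon=\varepsilon_0\Big(\frac\sigma{\sigma_0}\Big)^{\kappa/2}=\varepsilon_0\Big(\frac{t_0}t\Big)^{\frac{5-3\gamma}4},\qquad\text{and we assume }\ \sigma_0^{\kappa/2}\le\varepsilon_0.\tag{2.4}$$
Put $\mu=\varepsilon^{1/2}$ and $\ell=\sigma/\mu$. Since $\kappa<\frac43$, there is $\eta_0\in(0,\frac14]$ with $(1+\eta_0)\frac\kappa2\le1-\frac\kappa4$. Then
$$\sigma\le\ell\le\varepsilon^{1+\eta_0},\qquad \ell\,\varepsilon^{-1-\eta_0}\ \text{is nonincreasing in }s.\tag{2.5}$$

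The momentum equation shows that $\partial_s(\sigma^{-\kappa}\bar u)=O(\sigma^{-\kappa})$ in every $C^k$. Hence $\bar u=O(\sigma^{5\kappa/8})$ in every $C^k$. Differentiating (2.1) repeatedly, we obtain
$$|\sigma^i\partial_s^i\nabla^j\bar U|\le C_{ij}\,\varepsilon^{1+\eta_0}\qquad(i\ge1).\tag{2.6}$$

### 2.2 Notation

Let $n$ be the outward unit normal of $\Gamma$. Let $\mathsf p^a$, $a=1,2,3$, be the projections of the coordinate vectors onto $T\Gamma$, and let $\bar\partial_a$ be the derivative along $\mathsf p^a$. Repeated indices are summed. We write the front as
$$\{\omega+\psi(s,\omega)n(\omega):\omega\in\Gamma\},\qquad \psi(s_0,\cdot)=0,\qquad \chi_a=\bar\partial_a\psi.$$
Behind it we use coordinates $(x,\omega)$ defined by $Y=\omega+(\psi-x)n(\omega)$. The *layer* is the region
$$0\le x\le X_0\sigma,\qquad X_0=24C_*,\qquad C_*=1+\sup(|\bar u|+\bar c).$$
We identify $\{x=0\}$ with $\Gamma$. Functions on $\Gamma$ are extended to the layer independently of $x$.

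Set $\mathsf e^a=(I+(\psi-x)\nabla_\Gamma n)^{-1}\mathsf p^a$ and $\mathbf n_\psi=n-\mathsf e^a\chi_a$. Then
$$\nabla=-\mathbf n_\psi\partial_x+\mathsf e^a\bar\partial_a,\qquad \partial_s|_Y=\partial_s+\psi_s\partial_x.$$
Throughout the layer we put $\lambda=|\mathbf n_\psi|$, $\nu=\mathbf n_\psi/\lambda$, $V=\psi_s/\lambda$ and $m=u\cdot\nu+c-V$.

With $Z_a=\ell\bar\partial_a$, the problem in the layer becomes
$$\mathcal PW+\kappa\Pi W=\sigma\mathcal BW,\qquad \mathcal P=\sigma\partial_s+\mathcal A\,\sigma\partial_x+\mu A(U,\mathsf e^a)Z_a,\qquad \mathcal A=\psi_s-A(U,\mathbf n_\psi),\tag{2.7}$$
$$\psi_s=\bar u\cdot\mathbf n_\psi+\bar c\,h(\delta)\lambda\quad\text{on }\Gamma,\tag{2.8}$$
together with the first two relations in (2.2). The matrix $\mathcal B$ is a smooth function of $W,\bar U,\nabla\bar U$.

For $F=(F_q,F_u,F_S)$ define
$$F_\pm=cF_q\pm\nu\cdot F_u,\qquad F_\parallel=F_u-(\nu\cdot F_u)\nu,\qquad F_{\rm in}=(F_-,F_\parallel,F_S).$$
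The matrix $\mathcal A$ acts on $F_+$, $F_-$ and $(F_\parallel,F_S)$ as multiplication by
$$-\lambda m,\qquad \lambda(2c-m),\qquad \lambda(c-m),\tag{2.9}$$
respectively.

We call $\omega$, $\psi-x$, $\bar U$, $\nabla\bar U$ and their traces on $\Gamma$ the *slow variables*. A *coefficient* is a smooth function of the slow variables and of $W$, $W|_\Gamma$ and $\chi$. For example, $\psi_s,\mathcal A,\nu,c$ and $m$ are coefficients.

### 2.3 High-order Quantities

Let $\alpha=(i,j,\beta)$, where $\beta$ is a word in the letters $1,2,3$. Put $|\alpha|=i+j+|\beta|$ and
$$D^\alpha=\mathsf w_\alpha\,\partial_s^i\partial_x^j\bar\partial^\beta,\qquad \mathsf w_\alpha=\sigma^{i+j}\ell^{|\beta|},\qquad Z^\beta=\ell^{|\beta|}\bar\partial^\beta.$$
The letter $D$ stands for any of $\sigma\partial_s$, $\sigma\partial_x$, $Z_a$.

*When weighted operators are composed, all weights are placed to the left of all derivatives.* The only power of $\sigma$ that is differentiated in a commutation is the $\sigma^{-1}$ in the friction term of (2.1).

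For $\omega_0\in\Gamma$ let $\varphi=\ell^{-2}\exp\big(-\sqrt{1+|\omega-\omega_0|^2/\ell^2}\,\big)$. Then $\int_\Gamma\varphi\sim1$, $|Z\varphi|\lesssim\varphi$ and $\sigma\partial_s\varphi\le2\varphi$. Define
$$\|F\|^2=\frac1\sigma\int_0^{X_0\sigma}\!\!\int_\Gamma|F|^2\varphi,\qquad \|F\|_\Gamma^2=\int_\Gamma|F(x=0)|^2\varphi.$$
We write $\|F\|_k=\sum_{|\alpha|\le k}\|D^\alpha F\|$, and similarly $\|F\|_{k,\Gamma}$. The energy $\mathcal E[F]$ is defined like $\|F\|^2$, with $e(F)$ in place of $|F|^2$. Our high-order norm is
$$\mathcal S^N(s)=\sup_{\omega_0\in\Gamma}\Big(\|W\|_N+\sum_{|\beta|=N-1}\|Z^\beta\chi\|_\Gamma\Big).$$

### 2.4 Main Theorem

**Local well-posedness.** A datum $W(s_0)\in C^\infty(\overline G)$ determines all time derivatives of $(W,\psi)$ at $s_0$ through (2.7)–(2.8). It is *compatible* if these derivatives satisfy (2.2) to infinite order. This condition is necessary for a piecewise smooth solution with a single front.

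All admissible shocks of a polytropic gas are uniformly stable. So the following result applies in the original variables. Existence is due to Majda [14]. For persistence of regularity and the continuation criterion, see [16, Chapter 4].

**Theorem 2.1.** *A compatible datum with $\delta>0$ generates a unique solution that is smooth on both sides of a smooth front, on a maximal interval $[s_0,s_1)$. The solution equals the background ahead of the front. If $s_1<0$, then at least one of the following fails as $s\to s_1$:*

- *$U$ and the front stay bounded in $C^3$;*
- *the front stays uniformly embedded in a compact subset of $\mathcal O$;*
- *$\delta$ stays bounded away from $0$.*

We call a compatible datum *$(M,M',N)$-admissible* if at $s=s_0$
$$\delta>\varepsilon_0/M\ \text{ on }\Gamma,\qquad |\partial_x^jW|<M\varepsilon_0\sigma_0^{-j}\ \text{ in the layer}\quad(j\le2),\tag{2.10}$$
$$|\partial_x^j\bar\partial^\beta W|<M'\varepsilon_0\sigma_0^{-j}\ \text{ in the layer}\quad(j+|\beta|\le N),\qquad |\nabla^jW|<M'\varepsilon_0\sigma_0^{-j}\ \text{ in }\overline G\quad(j\le5).\tag{2.11}$$
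These are open conditions. Appendix A shows that such data exist with any prescribed positive profile $\delta/\varepsilon_0$ on $\Gamma$.

**Theorem 2.2.** *Let $\frac97<\gamma<\frac53$. Let the background be expanding on $\mathcal O$, and let $\Gamma=\partial G$ be any smooth closed surface with $G\Subset\mathcal O$. For each $M\ge1$ there is an integer $N$, and for each $M'$ there is $\varepsilon_*>0$, with the following property.*

*Suppose that $\sigma_0^{\kappa/2}\le\varepsilon_0\le\varepsilon_*$ and that the datum is $(M,M',N)$-admissible. Then the solution exists for all $t\ge t_0$. It is an entropy solution of (1.1), smooth on both sides of the single smooth shock*
$$\Sigma(t)=\{t(\omega+\psi\,n(\omega)):\omega\in\Gamma\}.$$
*Moreover:*

1. *$\psi$ converges in $C^1(\Gamma)$ as $t\to\infty$.*
2. *There is a continuous function $a_\infty\ge\frac1{2M}$ on $\Gamma$ such that, uniformly in $\omega$,*
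$$\delta(t,\omega)=\varepsilon_0\,(t_0/t)^{\frac{5-3\gamma}4}\,\big(a_\infty(\omega)+o(1)\big).$$
3. *Behind the shock, $|\nabla_{\mathbf X}\mathbf u-t^{-1}I|\lesssim t^{-1}\varepsilon(t)$.*

**Remark 2.3.** The constants depend on $\Gamma$ and $\bar U$ only through finitely many derivatives. The conclusion is therefore stable under perturbation of the front, of the interior datum and of the background. By Lemma 1.2, every affine motion with a smooth profile can serve as background. This gives global flows of finite mass that have both a shock and a physical vacuum boundary.

**Remark 2.4.** For $\gamma=\frac53$ we have $\kappa=0$, and (2.1) is the Euler system again. This classical symmetry (see [19]) turns local solutions into global ones. For every other $\gamma$ the friction is not integrable at $s=0$, and the problem does not reduce to the local theory.

**Remark 2.5.** The shock in Theorem 2.2 is weak, is present initially, and never reaches the vacuum boundary. We do not treat $\gamma\le\frac97$, where (2.5) fails, or $\gamma>\frac53$.

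**A priori assumptions.** We work on an interval $[s_0,s_1]$ on which the local solution satisfies
$$\mathcal S^N\le K\varepsilon,\qquad |Z\chi|\le\varepsilon,\qquad |\psi|+|\chi|\le\varepsilon_0,\tag{2.12}$$
with $N\ge12$. The dependence of constants matters, and we use three kinds.

- $C$ and $O(\cdot)$ depend only on $\gamma$, $\Gamma$, $\sup|\bar U|$ and $M$. **They do not depend on $N$.**
- $C_N$ may also depend on $N$, $M'$ and the derivatives of $\bar U$, but not on $K$.
- $C'$ may also depend on $K$.

No constant depends on $\varepsilon_0,\sigma_0,s$ or $\omega_0$. We choose $\varepsilon_*$ last, so that $C'$ times any positive power of $\varepsilon$ is small.

**Proposition 2.6 (Pointwise estimates).** *Under (2.12), for some $\eta\in(0,\eta_0]$ depending on $N$, the following hold in the layer, for every coefficient $\mathsf G$:*
$$\frac\varepsilon{2M}\le\delta\le C\varepsilon,\qquad |W|+|DW|+|D\,\sigma\partial_xW|+|D\mathsf G|+|m|\le C\varepsilon,\tag{2.13}$$
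$$|D^\alpha W|+|D^\alpha\mathsf G|\le C'\varepsilon^{1+\eta}\qquad\text{if }|\alpha|\le N-4\text{ and }|\beta|\ge1.\tag{2.14}$$
*On $\Gamma$,*
$$|\partial_s(W_+/\varepsilon)|\le C'\mu/\sigma,\qquad |\partial_s\chi|\le C'\varepsilon^{3/2}/\sigma.\tag{2.15}$$

**Proposition 2.7 (Energy estimate).** *If $N$ is large in terms of $C$, then (2.12) implies $\mathcal S^N\le C_N\varepsilon$.*

**Proposition 2.8 (Interior estimate).** *Under (2.12), everywhere behind the front,*
$$|W|\le C'\varepsilon_0,\qquad |\nabla^jW|\le C'\varepsilon\sigma^{-j}\quad(1\le j\le3).$$

*Proof of Theorem 2.2.* Fix $N$ as in Proposition 2.7. Take $K$ larger than twice the constant in that proposition and larger than the initial bound of Lemma A.1. Then (2.12) holds strictly at $s_0$.

The first bound in (2.12) is improved by Proposition 2.7, and the second by (2.14). The third is improved because $|\psi|\le C\sigma_0$ and, by (2.15), $|\chi|\le C'\varepsilon_0^{3/2}$. Hence (2.12) holds on the whole maximal interval.

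Propositions 2.6 and 2.8 now exclude each alternative in Theorem 2.1, so $s_1=0$. The right sides of (2.15) are integrable up to $s=0$. Also $\psi_s$ is bounded, $W_+=2\bar c\,\delta+O(\delta^2)$ on $\Gamma$, and $\bar c$ converges. This proves statements 1 and 2. Statement 3 follows from $\nabla_{\mathbf X}\mathbf u=t^{-1}(I+b\sigma\nabla u)$ and Proposition 2.8. ∎

We briefly describe the energy estimate. The usual symmetric energy dissipates at the front only at the rate $\varepsilon|W_+|^2$. The tangential velocity produced by a corrugated front enters the flux with the wrong sign. We therefore also commute the system with the ray derivative
$$L=\sigma\big(\partial_s|_Y+(u+c\nu)\cdot\nabla\big).$$
Because of (2.3), the tangential velocity of the commuted solution vanishes on the front to order $\varepsilon^2$. Its flux then controls the curvature of the front.

The resulting inequality has a growth rate independent of $N$, while each weighted derivative contributes a fixed damping. For large $N$ the damping wins.

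Three ingredients have precedents. Differentiating the equations to reach a dissipative boundary condition goes back to Blokhin [1]. Damping of high derivatives in self-similar variables is familiar from [15]. The scales $\sigma$ and $\ell$ are the paraxial scales of nonlinear acoustics.

## 3 Pointwise Estimates

In the variables $(x/\sigma,\omega/\ell)$ the layer has uniformly bounded geometry, and $\varphi$ changes by a bounded factor on unit balls. The Sobolev, trace and interpolation inequalities therefore hold with uniform constants.

**Lemma 3.1.** *Assume (2.12), and let $\mathsf G$ be a coefficient. Then*
$$|D^\alpha W|\le C'\varepsilon\quad(|\alpha|\le N-2),\qquad \|W\|_{N-1,\Gamma}\le C'\varepsilon,$$
$$|D^\alpha\mathsf G|\le C'\varepsilon\quad(1\le|\alpha|\le N-3),\qquad \|D^\alpha\mathsf G\|+\|D^\alpha\mathsf G\|_\Gamma\le C'\varepsilon\quad(1\le|\alpha|\le N-1).$$
*For a slow variable, the bounds on the second line hold with $\varepsilon^{1+\eta_0}$ in place of $\varepsilon$, and with $\varepsilon^{2+\eta_0}$ if $|\beta|\ge2$. In that case the $L^2$ bounds extend to $|\alpha|=N$.*

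*Proof.* The bounds for $W$ are the Sobolev and trace inequalities. Tangential derivatives of $\chi$ are bounded by interpolating between $Z\chi$ and $Z^{N-1}\chi$. Time derivatives of $\chi$ are removed one at a time by
$$\sigma\partial_s\chi_a=\mu Z_a\psi_s,\tag{3.1}$$
since $\psi_s$ is a coefficient.

A derivative $D^\alpha\psi$ is $\sigma$ times a derivative of $\psi_s$, or $\ell$ times a derivative of $\chi$, of order $|\alpha|-1$. With (2.5) and (2.6), this gives the bounds for the slow variables.

The general case follows from the chain rule. In each product, all factors except the one of highest order are estimated pointwise. ∎

*Proof of Proposition 2.6.* Let $\partial^\alpha$ be one of $1,\partial_x,\partial_x^2,\bar\partial_a$, and put $F=\partial^\alpha W$. Apply $\partial^\alpha$ to (2.7).

By Lemma 3.1, $|m|\le C'\varepsilon$ in the layer. The terms containing $m$, $\mathcal B$ or a differentiated coefficient are at most $C'\varepsilon^2/\mathsf w_\alpha$. The tangential term is at most $C'\mu\varepsilon/\mathsf w_\alpha$. By (2.9),
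$$\begin{aligned}
&\sigma\partial_sF_++\tfrac\kappa2(F_+-F_-)=E,&&(\sigma\partial_s+2\lambda c\,\sigma\partial_x)F_-+\tfrac\kappa2(F_--F_+)=E,\\
&(\sigma\partial_s+\lambda c\,\sigma\partial_x+\kappa)F_\parallel=E,&&(\sigma\partial_s+\lambda c\,\sigma\partial_x)F_S=E,
\end{aligned}\tag{3.2}$$
where each $E$ satisfies $|E|\le C'\varepsilon^{3/2}/\mathsf w_\alpha$.

*Step 1: the strength.* By (2.2) and (2.3), on $\Gamma$ the function $W_{\rm in}$ is $\delta^2$ times a coefficient. So $W_{\rm in}$ and its weighted derivatives along the front, up to order two, are bounded by $C'\varepsilon^2$.

The first equation of (3.2) then gives $|\sigma\partial_sW_++\frac\kappa2W_+|\le C'\varepsilon^{3/2}$ on $\Gamma$. This is the first bound in (2.15). It shows that $W_+/\varepsilon$ changes by at most $C'\varepsilon_0^{1/2}$, which proves the bounds on $\delta$. The second bound in (2.15) follows from (3.1).

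*Step 2: a maximum principle.* The zero-order terms in (3.2) cannot increase $\max(|F_+|,|F_-|,|F_\parallel|,|F_S|)$. Backward characteristics stay in the layer, and those of $F_+$ do not cross $\Gamma$.

For $\alpha\ne0$, the function $\mathsf w_\alpha\varepsilon^{-1-\eta_0}$ is nonincreasing by (2.5). Hence
$$\mathsf w_\alpha(s)\int_{s_0}^s\frac{\varepsilon^{3/2}}{\mathsf w_\alpha}\,\frac{ds'}\sigma\le C'\varepsilon(s)^{1+\eta_0}.\tag{3.3}$$
Integration along characteristics gives
$$\sup|F(s)|\le C\sup|F(s_0)|+C\sup_{[s_0,s]\times\Gamma}|F_{\rm in}|+C'\varepsilon^{1+\eta_0}/\mathsf w_\alpha.\tag{3.4}$$

*Step 3: normal derivatives.* On $\Gamma$, (3.2) with $\alpha=0$ gives $|(\partial_xW)_{\rm in}|\le C\varepsilon/\sigma$. The function $\varepsilon/\sigma$ increases with $s$. So (3.4) and (2.10) yield $|\sigma\partial_xW|\le C\varepsilon$. Integrating in $x$ gives $|W|\le C\varepsilon$, and then (3.2) gives $|\sigma\partial_sW|\le C\varepsilon$.

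Next apply $\sigma\partial_s$ to (2.7) and restrict to $\Gamma$. This gives
$$|\sigma^2(\partial_s\partial_xW)_{\rm in}|\le C(|W|+|\sigma\partial_sW|)+C'\varepsilon^{3/2}\le C\varepsilon.$$
Equation (3.2) for $\partial_xW$ now bounds $(\partial_x^2W)_{\rm in}$ on $\Gamma$ by $C\varepsilon/\sigma^2$. By (3.4) we get $|\sigma^2\partial_x^2W|\le C\varepsilon$. By (3.2) we get $|\sigma^2\partial_s\partial_xW|\le C\varepsilon$.

*Step 4: tangential derivatives.* On $\Gamma$ we have $|(\bar\partial W)_{\rm in}|\le C'\varepsilon^2/\ell$. So (3.4), (2.11) and (2.5) give $|ZW|\le C'\varepsilon^{1+\eta_0}$.

Similarly,
$$|\partial_s\bar\partial\chi|=|\bar\partial^2\psi_s|\le C'\varepsilon/\ell^2=C'\varepsilon^{3/2}/(\ell\sigma).$$
So (3.3) gives $|Z\chi|\le C'\varepsilon^{1+\eta_0}$.

Interpolating these two bounds with the pointwise bounds of Lemma 3.1 proves (2.14) for spatial derivatives of $W$ and $\chi$. Time derivatives are removed by (2.7) and (3.1), at the cost of errors bounded by $C'\varepsilon^{3/2}$. The chain rule then gives (2.14) for every coefficient. The remaining bounds in (2.13) follow. ∎

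## 4 Tangential Energy Estimates

We begin with the basic energy inequality. Define the boundary flux
$$\mathcal F[F]=\int_\Gamma\lambda\Big(\frac m2F_+^2-\frac{2c-m}2F_-^2-(c-m)\big(|F_\parallel|^2+F_S^2\big)\Big)\varphi.$$
By (2.13), $m\ge C^{-1}\varepsilon$ on $\Gamma$. Hence
$$\mathcal F[F]\ge C^{-1}\varepsilon\|F\|_\Gamma^2-C\|F_{\rm in}\|_\Gamma^2.\tag{4.1}$$

**Lemma 4.1.** *Let $F$ be a weighted quantity whose total weight $\mathsf w(s)$ satisfies $\sigma\partial_s\mathsf w\le-(\frac23N-2)\mathsf w$. Then*
$$\sigma\frac d{ds}\mathcal E[F]+\mathcal F[F]\le\Big(C-\frac43N\Big)\mathcal E[F]+C\|F\|\,\|\mathcal PF\|.\tag{4.2}$$

*Proof.* Pair $\mathcal PF$ with $F$ in the form $e$ and integrate by parts. Derivatives of the coefficients and of $\varphi$ contribute at most $C\mathcal E[F]$, by (2.13). The weight gives the damping term.

At $x=0$ we obtain $\mathcal F[F]$, by (2.9) and the identity $e(F)=\frac12F_+^2+\frac12F_-^2+|F_\parallel|^2+F_S^2$. The term at $x=X_0\sigma$ has a favorable sign, because the eigenvalues of $\mathcal A$ are at least $-C\varepsilon>-X_0$. ∎

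We have $\sigma\partial_s\ell\le-\frac23\ell$ and $\sigma\partial_s\varepsilon^{-1}\le\frac23\varepsilon^{-1}$. So all the weights used below satisfy the hypothesis of the lemma.

For the rest of this section, fix a word $\beta$ with $|\beta|=N-1$, and set
$$H=Z^\beta W,\qquad \vartheta_a=Z^\beta\chi_a.$$
On $\Gamma$, let $\mathsf t^a=\mathsf e^a-(\mathsf e^a\cdot\nu)\nu$, and define
$$\begin{gathered}
T=\sigma\big(\partial_s|_Y+(u_\parallel+V\nu)\cdot\nabla\big)=\sigma\partial_s+\mu v^aZ_a,\qquad v^a=(u_\parallel+V\nu)\cdot\mathsf e^a,\\
\nabla^\perp=\sigma\nu\cdot\nabla=-\lambda\sigma\partial_x+\mu(\nu\cdot\mathsf e^a)Z_a,\qquad \nabla^\parallel=\mu\,\mathsf t^aZ_a,\qquad \operatorname{div}^\parallel F_u=\mu\,\mathsf t^a\cdot Z_aF_u.
\end{gathered}$$
The operator $T$ is tangent to the front. In the layer,
$$L=\sigma\partial_s-\lambda m\,\sigma\partial_x+\mu(u+c\nu)\cdot\mathsf e^aZ_a,$$
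and on $\Gamma$ we have $L=T+m\nabla^\perp$.

On $\Gamma$ the material derivative, multiplied by $\sigma$, equals $T-(c-m)\nabla^\perp$. Therefore, for any $F$,
$$\begin{aligned}
(\mathcal PF)_+&=(LF)_++c\operatorname{div}^\parallel F_u,\\
(\mathcal PF)_-&=(TF)_--(2c-m)(\nabla^\perp F)_-+c\operatorname{div}^\parallel F_u,\\
(\mathcal PF)_\parallel&=(TF)_\parallel-(c-m)(\nabla^\perp F)_\parallel+c^2\nabla^\parallel F_q,\\
(\mathcal PF)_S&=(TF)_S-(c-m)(\nabla^\perp F)_S.
\end{aligned}\tag{4.3}$$

On $\Gamma$, the letter $R$ denotes any function with $\|R\|_\Gamma\le C'\varepsilon^{2+\eta}$.

**Lemma 4.2.** *In the layer,*
$$\mathcal PH=-\kappa\Pi H+\mathsf b_1H+\mathsf b_2H|_\Gamma+\mathsf b_3\vartheta+R_0,\tag{4.4}$$
*where $|\mathsf b_i|+|D\mathsf b_i|\le C\varepsilon$ and $\|R_0\|_1+\|R_0\|_\Gamma\le C'\varepsilon^{2+\eta}$. On $\Gamma$, with $\theta=-\lambda^{-1}\mathsf t^a\vartheta_a$,*
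$$H_u=\bar cf'H_q\,\nu+\bar cf\,\theta+R_1,\qquad H_S=g'H_q+R_1,\tag{4.5}$$
$$T\vartheta_a=\mu\lambda\bar ch'Z_aH_q+R.\tag{4.6}$$
*Here $R_1$, $ZR_1$ and $\sigma\partial_sR_1$ are of type $R$.*

*Proof.* For a coefficient $\mathsf G$, the chain rule gives
$$Z^\beta\mathsf G=\mathsf G_WH+\mathsf G_{W|_\Gamma}H|_\Gamma+\mathsf G_\chi\vartheta+R_1.\tag{4.7}$$
The remainder consists of $Z^\beta$ applied to slow variables, and of products in which at least two factors carry a $Z$.

Apply one more $D$ to such a product. Its highest factor has order at most $N-1$, and is bounded in $L^2$ by $C'\varepsilon$. Every other factor that carries a $Z$ has order at most $N-4$, and is bounded pointwise by (2.14). The slow terms are covered by Lemma 3.1. Hence $R_1$ and $DR_1$ are bounded by $C'\varepsilon^{2+\eta}$ in both $\|\cdot\|$ and $\|\cdot\|_\Gamma$.

Now apply $Z^\beta$ to (2.7). By (4.7), the term $-(Z^\beta\mathcal A)\sigma\partial_xW$ produces the three terms with $\mathsf b_i$. Each $\mathsf b_i$ is a coefficient times $\sigma\partial_xW$, so (2.13) bounds it and its first derivatives.

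The remaining terms have the forms
$$Z^k\mathcal A\cdot Z^{N-1-k}\sigma\partial_xW\quad(1\le k\le N-2),\qquad \mu Z^kA(U,\mathsf e^a)\cdot Z^{N-k}W\quad(1\le k\le N-1),$$
together with $\sigma Z^\beta(\mathcal BW)$ and the commutators of the fields $Z_a$, which carry a factor $\ell$. In each displayed product both factors contain a $Z$, so the same argument applies. After one more $D$, derivatives of order $N$ fall only on $W$ in the interior or on slow variables. This proves (4.4).

Formula (4.5) is (4.7) applied to (2.2), since $\partial\nu/\partial\chi_a=-\lambda^{-1}\mathsf t^a$.

On $\Gamma$ we have $\bar u+\bar ch\nu=u_\parallel+V\nu$. So (4.7) applied to (2.8) gives
$$Z^\beta\psi_s=\lambda\bar ch'H_q-v^d\vartheta_d+R_1.$$
Apply $\mu Z_a$ to this identity and use (3.1). The commutators of the fields $\bar\partial_a$ show that $Z_a\vartheta_d=Z_d\vartheta_a+R$. Terms in which $Z_a$ falls on a coefficient are of type $R$, by (2.14). This gives (4.6). ∎

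The next lemma contains the key cancellation. On $\Gamma$ put
$$I=|ZH|+|\sigma\partial_xH|,\qquad J=|LH|+|H|.$$

**Lemma 4.3.** *On $\Gamma$,*
$$|H_{\rm in}|+|(LH)_{\rm in}|\le C\varepsilon(J+|\vartheta|)+C\varepsilon^2I+R,\tag{4.8}$$
$$|(ZH)_{\rm in}|\le C\varepsilon(I+|Z\vartheta|)+R,\tag{4.9}$$
$$|(\sigma\partial_xH)_{\rm in}|\le C\mu|ZH|+C(J+\varepsilon I+\varepsilon|\vartheta|)+R,\tag{4.10}$$
$$\varepsilon\|Z\vartheta\|_\Gamma\le C\mu^{-1}\|J\|_\Gamma+C\|\vartheta\|_\Gamma+C'\varepsilon^{1+\eta}.\tag{4.11}$$

*Proof.* The bound for $H_{\rm in}$ follows from (4.5) and (2.3). Applying $Z$ to (4.5) gives (4.9). We also note that
$$|\mathcal PH|\le C(|H|+\varepsilon|\vartheta|)+R,\qquad |TH|\le J+C\varepsilon I.\tag{4.12}$$

By (4.6) and (2.13),
$$T\theta=-\bar ch'\nabla^\parallel H_q+O(\varepsilon)|\vartheta|+R.$$
Apply $T$ to (4.5) and use both relations in (2.3). We obtain
$$|(TH)_-|+|(TH)_S|\le C\varepsilon(|TH|+|H|+|\vartheta|)+R,$$
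$$(TH)_\parallel=-cm\,\nabla^\parallel H_q+O(\varepsilon^2)|ZH|+O(\varepsilon)(|H|+|\vartheta|)+R.\tag{4.13}$$

The first line of (4.3) bounds $\operatorname{div}^\parallel H_u$ by $C(|LH|+|\mathcal PH|)$. The second and fourth lines then give
$$|(\nabla^\perp H)_-|+|(\nabla^\perp H)_S|\le C(J+\varepsilon I+\varepsilon|\vartheta|)+R.$$
The third line gives the same bound for $(\nabla^\perp H)_\parallel$, with the additional term $C\mu|ZH|$. This proves (4.10). Since $L=T+m\nabla^\perp$, it also proves (4.8) for $(LH)_-$ and $(LH)_S$.

For the tangential component, the third line of (4.3) yields
$$(LH)_\parallel=\frac c{c-m}\Big((TH)_\parallel+cm\,\nabla^\parallel H_q\Big)-\frac m{c-m}(\mathcal PH)_\parallel.$$
By (4.13), the terms containing $\nabla^\parallel H_q$ cancel. This completes the proof of (4.8).

It remains to prove (4.11). Since $\mathsf t^a\cdot\nu=0$, formula (4.5) gives
$$\operatorname{div}^\parallel H_u=-\mu\bar cf\lambda^{-1}(\mathsf t^a\cdot\mathsf t^d)Z_a\vartheta_d+R.$$
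We have $f\ge C^{-1}\varepsilon$. So the first line of (4.3) and (4.12) imply
$$\varepsilon\mu\,\|(\mathsf t^a\cdot\mathsf t^d)Z_a\vartheta_d\|_\Gamma\le C\big(\|J\|_\Gamma+\varepsilon\|\vartheta\|_\Gamma\big)+C'\varepsilon^{2+\eta}.\tag{4.14}$$

Let $\Phi=Z^\beta\psi$. Commuting the tangential fields shows that $\vartheta_d-\bar\partial_d\Phi$ and its $Z$-derivatives are of type $R$. The operator $(\mathsf p^a\cdot\mathsf p^d)\bar\partial_a\bar\partial_d$ equals $\Delta_\Gamma$ up to first-order terms, and $\mathsf t^a-\mathsf p^a=O(\varepsilon_0)$. Integration by parts, with $|Z\varphi|\le C\varphi$, gives
$$\ell\|\nabla_\Gamma^2\Phi\|_\Gamma\le C\big(\ell\|\Delta_\Gamma\Phi\|_\Gamma+\|\nabla_\Gamma\Phi\|_\Gamma\big).$$
Therefore
$$\|Z\vartheta\|_\Gamma\le C\|(\mathsf t^a\cdot\mathsf t^d)Z_a\vartheta_d\|_\Gamma+C\|\vartheta\|_\Gamma+C'\varepsilon^{2+\eta}.$$
Together with (4.14), this proves (4.11). ∎

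For constants $\mathsf a$ and $\mathsf B$ to be chosen, define
$$\mathcal E_\beta=\sum_a\mathcal E[Z_aH]+\mathsf a\,\mathcal E[\sigma\partial_xH]+\mathsf B\,\mathcal E[\varepsilon^{-1}LH]+\mathsf B\,\mathcal E[\varepsilon^{-1}H]+\|\vartheta\|_\Gamma^2,$$
$$\mathcal D_\beta=\varepsilon\|I\|_\Gamma^2+\varepsilon^{-1}\|J\|_\Gamma^2.$$

**Proposition 4.4.** *There are $\mathsf a,\mathsf B>0$, independent of $N$, such that*
$$\sigma\frac d{ds}\mathcal E_\beta+C^{-1}\big(\mathcal D_\beta+\varepsilon^2\|Z\vartheta\|_\Gamma^2\big)\le\Big(C-\frac43N\Big)\mathcal E_\beta+C'\varepsilon^{2+2\eta}.\tag{4.15}$$

*Proof.* We apply (4.2) to the four kinds of quantity $F$ in $\mathcal E_\beta$.

*Fluxes.* Take $\mathsf a\le1\le\mathsf B$. By (4.1) and Lemma 4.3, the weighted sum of the fluxes is at least
$$\begin{aligned}
&(C^{-1}-C\mathsf a)\,\varepsilon\|ZH\|_\Gamma^2+C^{-1}\mathsf a\,\varepsilon\|\sigma\partial_xH\|_\Gamma^2+(C^{-1}\mathsf B-C)\,\varepsilon^{-1}\|J\|_\Gamma^2\\
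&\qquad-C\mathsf B\big(\varepsilon\mathcal D_\beta+\|\vartheta\|_\Gamma^2\big)-C'\mathsf B\,\varepsilon^{2+2\eta}.
\end{aligned}$$
Choose $\mathsf a$ small and $\mathsf B$ large. The sum is then at least
$$C^{-1}\mathcal D_\beta-C\mathcal E_\beta-C'\varepsilon^{2+2\eta}.$$

*Sources.* We claim that each $F$ satisfies
$$\|\mathcal PF\|\le C\big(\mathcal E_\beta^{1/2}+\mathcal D_\beta^{1/2}\big)+C'\varepsilon^{1+\eta}.\tag{4.16}$$
For $F=\varepsilon^{-1}H$ this follows directly from (4.4).

For the other three, apply $Z$, $\sigma\partial_x$ or $\varepsilon^{-1}L$ to (4.4). Each of $Z$, $\sigma\partial_x$ and $L$ is scalar, and its coefficient of $\partial_s$ is constant. By (2.13), its commutator with $\mathcal P$ therefore has the form $O(\varepsilon)\sigma\partial_x+O(\varepsilon)Z$. Even after division by $\varepsilon$, the commutator term is bounded by $C\mathcal E_\beta^{1/2}$.

The friction term, the term with $\mathsf b_1$, and the terms in which $\mathsf b_2$ or $\mathsf b_3$ is differentiated are bounded by $C(\mathcal E_\beta^{1/2}+\mathcal D_\beta^{1/2})$. The remainder contributes at most $C'\varepsilon^{1+\eta}$.

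What is left is bounded by a constant times
$$\varepsilon\|ZH\|_\Gamma+\varepsilon\|Z\vartheta\|_\Gamma+\|L(H|_\Gamma)\|+\|L\vartheta\|.$$
The first term is controlled by $\mathcal D_\beta^{1/2}$, and the second by (4.11). On functions independent of $x$ we have $L=T+O(\varepsilon)\mu Z$ throughout the layer. So the last two terms are controlled by (4.12), (4.6) and (4.11). This proves (4.16).

*The front.* Integrate the transport term in $T$ by parts and use (4.6). This gives
$$\sigma\frac d{ds}\|\vartheta\|_\Gamma^2\le\Big(C-\frac43N\Big)\|\vartheta\|_\Gamma^2+\|\vartheta\|_\Gamma\big(C\mathcal D_\beta^{1/2}+C'\varepsilon^{2+\eta}\big).$$

We add these inequalities and absorb the terms containing $\mathcal D_\beta^{1/2}$ by Young's inequality. Finally, (4.11) allows us to include $\varepsilon^2\|Z\vartheta\|_\Gamma^2$ on the left. ∎

## 5 Normal and Time Derivatives

For $\alpha=(i,j,\beta)$ let $k(\alpha)=i+j$. Set
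$$\mathcal D=\varepsilon\sum_{|\alpha|=N}\|D^\alpha W\|_\Gamma^2+\varepsilon^2\sum_{|\beta|=N}\|Z^\beta\chi\|_\Gamma^2.$$

**Lemma 5.1.** *Let $|\alpha|=N$ and $k(\alpha)\ge1$. Then*
$$\|\mathcal PD^\alpha W\|\le C\|D^\alpha W\|+C_N\|W\|_{N-1}+C_N\mu\mathcal D^{1/2}+C'\varepsilon^2,\tag{5.1}$$
$$\|(D^\alpha W)_{\rm in}\|_\Gamma\le C_N\mu\!\!\sum_{\substack{|\alpha'|=N\\k(\alpha')<k(\alpha)}}\!\!\|D^{\alpha'}W\|_\Gamma+C_N\|W\|_{N-1,\Gamma}+C_N\mu\mathcal D^{1/2}+C'\varepsilon^2.\tag{5.2}$$

*Proof.* Suppose first that $j=0$, so that $i\ge1$. By (3.1), $D^\alpha\chi_a=\mu D^{\alpha'}\psi_s$, where $\alpha'$ has order $N$ and one time derivative fewer. The chain rule gives
$$\|D^{\alpha'}\psi_s\|_\Gamma\le C\big(\|D^{\alpha'}W\|_\Gamma+\|D^{\alpha'}\chi\|_\Gamma\big)+C'\varepsilon.$$
By induction on $i$,
$$\varepsilon\|D^\alpha\chi\|_\Gamma+\varepsilon\|D^\alpha W\|_\Gamma\le C_N\mu\mathcal D^{1/2}+C'\varepsilon^2\qquad(j=0).\tag{5.3}$$

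Now apply $D^\alpha$ to (2.7). The friction gives the first two terms on the right of (5.1). By Lemma 3.1, all other terms are bounded by $C'\varepsilon^2$, except possibly $(D^\alpha\mathcal A)\sigma\partial_xW$.

If $j\ge1$, at most $N-1$ derivatives fall on the $x$-independent arguments of $\mathcal A$. So this term is also bounded by $C'\varepsilon^2$. If $j=0$, it is controlled by (5.3). This proves (5.1).

We prove (5.2) by induction on $j$. For $j=0$, differentiate (2.2) and use (2.3). This gives
$$\|(D^\alpha W)_{\rm in}\|_\Gamma\le C\varepsilon\big(\|D^\alpha W\|_\Gamma+\|D^\alpha\chi\|_\Gamma\big)+C'\varepsilon^2,$$
and (5.3) applies.

For $j\ge1$, apply $D^{(i,j-1,\beta)}$ to (2.7) and take the incoming components on $\Gamma$. By (2.9), the corresponding eigenvalues of $\mathcal A$ are bounded below. Hence
$$\|(D^\alpha W)_{\rm in}\|_\Gamma\le C\|(D^{(i+1,j-1,\beta)}W)_{\rm in}\|_\Gamma+C\mu\|ZD^{(i,j-1,\beta)}W\|_\Gamma+C_N\|W\|_{N-1,\Gamma}+C'\varepsilon^2.$$
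The first term on the right has the same $k$ and a smaller $j$. The second has a smaller $k$. This closes the induction. ∎

**Lemma 5.2.** *For each $\tau>0$,*
$$\|W\|_{N-1}+\|W\|_{N-1,\Gamma}\le\tau\sum_{|\alpha|=N}\|D^\alpha W\|+C_{N,\tau}\,\varepsilon+C'\varepsilon^2.$$

*Proof.* Use (2.7) to remove the time derivatives. A derivative of order at most $N-1$ becomes a combination of spatial derivatives of no higher order, with coefficients bounded by $C_N$. By Lemma 3.1, the error is at most $C'\varepsilon^2$ in both norms. Now use the trace and interpolation inequalities, together with the bound $|W|\le C\varepsilon$ from (2.13). ∎

*Proof of Proposition 2.7.* For a small constant $\mathsf a_N>0$ define
$$\mathcal E=\sum_{|\beta|=N-1}\mathcal E_\beta+\sum_{|\alpha|=N,\ k(\alpha)\ge1}\mathsf a_N^{k(\alpha)}\,\mathcal E[D^\alpha W].$$
We use (4.15) for the first sum. For the second we use (4.1), (4.2) and Lemma 5.1.

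Since $\mu^2=\varepsilon$, the square of the first term in (5.2) is a multiple of the dissipation at levels below $k(\alpha)$. The dissipation at level $k=0$, including that of the front, is supplied by (4.15). If $\mathsf a_N$ is small, each level is absorbed by the preceding ones. We obtain
$$\sigma\frac{d\mathcal E}{ds}+C_N^{-1}\mathcal D\le\Big(C-\frac43N\Big)\mathcal E+C_N\varepsilon\mathcal D+C_N\big(\|W\|_{N-1}^2+\|W\|_{N-1,\Gamma}^2\big)+C'\varepsilon^{2+2\eta}.$$

The constant $C$ does not depend on $N$. Fix $N\ge12$ with $\frac43N-C\ge3$. Apply Lemma 5.2 with $\tau$ small, and then take $\varepsilon_*$ small. This gives
$$\sigma\frac{d\mathcal E}{ds}\le-2\mathcal E+C_N\varepsilon^2.$$
Lemma A.1 gives $\mathcal E(s_0)\le C_N\varepsilon_0^2$. Since $\sigma\partial_s\varepsilon^2=-\kappa\varepsilon^2$ and $\kappa<2$, it follows that $\mathcal E\le C_N\varepsilon^2$.

This bound is uniform in $\omega_0$. With Lemma 5.2, it yields $\mathcal S^N\le C_N\varepsilon$. ∎

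## 6 The Region Behind the Layer

*Proof of Proposition 2.8.* We have $\sigma\nabla=-\mathbf n_\psi\sigma\partial_x+\mu\mathsf e^aZ_a$. So Lemma 3.1 gives
$$\sigma^j|\nabla^jW|\le C'\varepsilon\qquad(j\le5)\tag{6.1}$$
in the layer. The layer contains every point behind the front within distance $12C_*\sigma$ of it, and the front moves with speed at most $C_*$.

Consider a point $Y_1$ behind the front at time $s=-\sigma$, at distance $d$ from it. If $d\le8C_*\sigma$, we apply (6.1). Otherwise put
$$\sigma_2=\min\{\sigma_0,\ d/(8C_*)\}\ge\sigma,\qquad s_2=-\sigma_2,\qquad \varepsilon_2=\varepsilon(s_2).$$
During $[s_2,s]$ the front stays at distance at least $7C_*\sigma_2$ from $Y_1$. So the truncated cone with sections $B(Y_1,2C_*\sigma_2+C_*\sigma')$, for $\sigma\le\sigma'\le\sigma_2$, lies behind the front.

On the base of this cone we have $\sigma_2^j|\nabla^jW|\le C'\varepsilon_2$ for $j\le5$. If $\sigma_2=\sigma_0$, this is (2.11). If $\sigma_2<\sigma_0$, the base lies within distance $12C_*\sigma_2$ of the front, and (6.1) applies.

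Rescale space and time by $\sigma_2$. Then $W$ solves a symmetric hyperbolic system on a cone of height less than $1$, with data bounded by $C'\varepsilon_2$ in $H^5$. The lateral boundary is spacelike as long as $W$ is small.

The friction commutes with spatial derivatives and is nonnegative in the form $e$. It does not enter $\partial_sc$. It can therefore be dropped from the energy inequality. The standard $H^5$ estimate and a continuity argument give
$$\sigma_2^j|\nabla^jW(s,Y_1)|\le C'\varepsilon_2\qquad(j\le3).$$
For $j\ge1$ the function $\varepsilon\sigma^{-j}$ increases with $s$. This proves the proposition. ∎

## Appendix A Admissible Data

**Lemma A.1.** *For an $(M,M',N)$-admissible datum, $\mathcal S^N(s_0)\le C_N\varepsilon_0$ and $\mathcal E(s_0)\le C_N\varepsilon_0^2$.*

*Proof.* Use (2.7), (2.8) and $\partial_s\chi=\bar\partial\psi_s$ to compute time derivatives at $s_0$. Each time derivative costs at most a factor $\sigma_0^{-1}$, and every term in (2.7) contains a factor of $W$ or of one of its derivatives. By induction on $i$,
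$$|\partial_s^i\partial_x^j\bar\partial^\beta W|\le C_N\varepsilon_0\sigma_0^{-i-j}\qquad(i+j+|\beta|\le N).$$
At $s_0$ we also have $\chi=0$. The components of $\mathcal E_\beta$ that carry the factor $\varepsilon^{-1}$ also carry $\ell^{N-1}\le\varepsilon$. The lemma follows. ∎

**Lemma A.2.** *Let $a\in C^\infty(\Gamma)$ be positive. There are $M$ and constants $M'(N)$ with the following property. Whenever $\varepsilon_0$ is small and $\sigma_0^{\kappa/2}\le\varepsilon_0$, there is a datum with $\delta=\varepsilon_0a$ that is $(M,M'(N),N)$-admissible for every $N$.*

*Proof.* We choose the jets $w_j=\sigma_0^j\partial_x^jW|_\Gamma$ recursively, so that all tangential derivatives of $w_j$ are bounded by constants times $\varepsilon_0$. The jet $w_0$ is given by (2.2). For $j\ge1$ we impose $(w_j)_+=0$.

By (2.7), at $s=s_0$ and on $\Gamma$,
$$\sigma_0^j\partial_s^jW=(-\mathcal A)^jw_j+F_j.$$
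By (2.3), the $j$th time derivative of the jump conditions reads
$$(\sigma_0^j\partial_s^jW)_{\rm in}=\mathsf r\,\sigma_0^j\partial_s^jW_q+F_j',\qquad \mathsf r=O(\varepsilon_0).$$
The terms $F_j$ and $F_j'$ depend only on $w_0,\dots,w_{j-1}$. As in Lemma A.1, they are of size $\varepsilon_0$ together with their tangential derivatives.

Put $v=(-\mathcal A)^jw_j$. Then $v_+=0$ and $v_q=v_-/(2c)$. So the condition is a linear system for $v_{\rm in}$ whose matrix is $I+O(\varepsilon_0)$. By (2.9), its solution determines $(w_j)_{\rm in}$ with the required bounds.

Finally, let $\zeta$ be a smooth cutoff that equals $1$ near $0$ and is supported in $[-1,1]$. Set
$$W=\sum_{j\ge0}w_j\,\frac{(x/\sigma_0)^j}{j!}\,\zeta(\Lambda_jx/\sigma_0).$$
Choose $\Lambda_j\ge1$ increasing fast enough, independently of $\varepsilon_0$ and $\sigma_0$. As in Borel's lemma, the series converges in every $C^k$ in the variables $(x/\sigma_0,\omega)$, with bounds $C_k\varepsilon_0$. The resulting datum is compatible and satisfies (2.10)–(2.11). ∎
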